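\documentclass[a4paper, 11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[left=2.5cm,right=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}

\title{On the first arithmetic progression of $k$ primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the primes below $\exp(\exp(Ck^3))$ contain a $k$-term arithmetic progression, and that every reduced residue class modulo $q$ contains such a progression of primes below $(2q)^{\exp(Ck^3)}$, where $C$ is an absolute constant.
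\end{abstract}

\maketitle

\section{Introduction}
Green and Tao~\cite{GT08} proved that the primes contain arithmetic progressions of every length $k$. It is natural to ask how far one has to look for the first of them. We give a doubly exponential bound, in a form which also contains Linnik's theorem.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For all positive integers $k,a,q$ with $(a,q)=1$, there are $k$ distinct primes in arithmetic progression, all congruent to $a$ modulo $q$ and all at most $(2q)^{\exp(Ck^3)}$. In particular, for large $x$ the primes up to $x$ contain a progression of length $\gg(\log\log x)^{1/3}$.
\end{theorem}

The same holds for every linear system of finite complexity.

\begin{theorem}\label{systems}
There is an absolute constant $C$ with the following property. Let $\psi_1,\dots,\psi_t:\Z^d\to\Z$ be affine-linear forms whose coefficients and constant terms are at most $H$ in absolute value, where $H\ge3$ is an integer, and let $k\ge d+t$. Suppose that
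\begin{enumerate}[(a)]
\item the linear parts $\dot\psi_i$ are nonzero and pairwise non-proportional;
\item for each prime $p$ there is $n\in\Z^d$ with $p\nmid\psi_1(n)\cdots\psi_t(n)$;
\item there is $x\in\R^d$ with $\dot\psi_i(x)>0$ for all $i$.
\end{enumerate}
Then there is $n\in\Z^d$ for which $\psi_1(n),\dots,\psi_t(n)$ are distinct primes, each at most $H^{\exp(Ck^3)}$.
\end{theorem}

For $q=1$, Green and Tao~\cite{GTnote} extracted from their proof, and from Gowers's bound in Szemer\'edi's theorem~\cite{Gow01}, a bound which is a tower of seven exponentials in $k$. The truth is expected to be below $k!+1$; see Granville~\cite{Gra08}. The later quantitative work of Tao and Ter\"av\"ainen~\cite{TT25}, Leng~\cite{Len23}, and Ter\"av\"ainen and Wang~\cite{TW26} concerns fixed $k$, as does the recently announced quasipolynomial bound in Szemer\'edi's theorem~\cite{OAIa}. We know of no earlier doubly exponential bound, even under the Generalised Riemann Hypothesis.

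The existence of $n$ in Theorem~\ref{systems} is the theorem of Green, Tao and Ziegler~\cite{GT10,GT12,GTZ12}, and the question of its size goes back to Baker~\cite{Bak67}. Liu and Tsang~\cite{LT89} obtained a polynomial bound for one equation in three primes (see~\cite{CT17} for an explicit exponent), using the circle method, which does not reach systems of higher complexity. For those, Bienvenu~\cite{Bie17} allowed coefficients as large as a power of the logarithm of the primes. Shao and Ter\"av\"ainen~\cite{ST21} treated residue classes to \emph{almost all} moduli of polynomial size. Theorem~\ref{systems} seems to be new even for fixed $d$ and $t$. Our results are unconditional and effective, and we do not use the zero-free half-plane announced in~\cite{OAIb}.

Our starting point is the major arc estimate of Wang~\cite{Wan20} for S\'ark\"ozy's theorem on shifted primes. There the terms of the explicit formula are retained on the major arcs. They are then compared with the main term by means of the log-free density estimate and the exceptional zero repulsion, which pays for the loss in the main term when there is an exceptional zero. We retain these terms throughout the count of the whole system, and make the comparison at the very end. Approximants to $\Lambda$ built from zeros were also used by Green~\cite{Gre24}, and our choice between two scales follows Ruzsa and Sanders~\cite{RS08}.

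Two further ingredients are needed. The first is a \emph{bounded} approximant. The usual truncated divisor sums are only bounded in terms of the divisor function, and this would cost us a third exponential. We use instead the functions $\zeta(1+\alpha)\prod_{p\mid n}(1-p^{-\alpha})$ with $\alpha>0$, and extrapolate to $\alpha=0$ at Chebyshev nodes, somewhat as in the approximate inclusion--exclusion of Linial and Nisan~\cite{LN90}.

The second is a way to pass from Fourier estimates to Gowers norms with explicit polynomial losses, for which we use neither Szemer\'edi's theorem nor an inverse theorem. We follow the degree lowering strategy of Peluse and Prendiville~\cite{Pel19,PP24}, applied to bilinear sums. The analysis of the frequencies of derivatives begins as in Gowers~\cite{Gow01}, and working modulo functions of fewer variables is in the spirit of Manners~\cite{Man18}. Grimmelt and Ter\"av\"ainen~\cite{GrT26} have lowered degrees by averaging over coefficients in a different setting.

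Section~\ref{sec zeros} collects the facts about zeros. In Section~\ref{sec major} we construct the approximant and prove the major arc estimate. Section~\ref{sec lowering} contains the degree lowering, and the theorems are deduced in Section~\ref{sec proof}.

\section{Notation}
All implied constants are absolute. We may enlarge $k$, so we assume that it exceeds a large absolute constant, and we put
$$B:=\lceil\exp(C_1k^3)\rceil,$$
where $C_1\ge1$ is the absolute constant of Proposition~\ref{lowering}. We write $[N]=\{1,\dots,N\}$, $e(\theta)=e^{2\pi i\theta}$ and $\widehat f(\theta)=\sum_nf(n)e(-n\theta)$. The symbol $*$ means Dirichlet convolution, $\E$ an average, $\mc C$ complex conjugation, and $\Sigma v$ the sum of the coordinates of $v$. We put $c_p(y)=p1_{p\mid y}-1$. The profinite integers $\hZ=\prod_p\Z_p$ carry their Haar probability measure.

Given a large integer $N$, fix a prime $N'\in(4N,8N]$ and let $G=\Z/N'\Z$, with dual group $\widehat G=\frac1{N'}\Z/\Z\subset\T$. Functions supported on $[N]$ are also viewed as functions on $G$. Let $\partial_hf(y)=f(y)\overline{f(y+h)}$ and $\partial_{(h_1,\dots,h_s)}=\partial_{h_1}\cdots\partial_{h_s}$. For $f$ on $G$, and for $b$ supported on $[L]$, the Gowers norms are given by
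$$\|f\|_{U^s}^{2^s}=\E_{y\in G,\,h\in G^s}\partial_hf(y),\qquad \|b\|_{U^s[L]}^{2^s}=L^{-s-1}\sum_{n\in\Z,\,h\in\Z^s}\partial_hb(n).$$
For $f$ supported on $[N]$ we have $\|f\|_{U^s}\asymp\|f\|_{U^s[N]}$.

Let $x,x'$ lie in a product of $s$ finite sets and let $\omega\in\{0,1\}^s$. The point $x^\omega$ has $a$th coordinate $x_a$ if $\omega_a=0$ and $x_a'$ otherwise. If each $b_a$ is $1$-bounded and independent of $x_a$, then $s$ applications of Cauchy--Schwarz give the \emph{box inequality}
\begin{equation}\label{box}
\Big|\E_x\Phi(x)\prod_{a=1}^sb_a(x)\Big|^{2^s}\le\E_{x,x'}\prod_\omega\mc C^{|\omega|}\Phi(x^\omega).
\end{equation}
In particular the right-hand side is nonnegative, and a set of density $\delta$ contains all the $x^\omega$ for a proportion at least $\delta^{2^s}$ of the pairs $(x,x')$. If $x\in G^s$ and $\Phi(x)=f(\Sigma x)$, the right-hand side is $\|f\|_{U^s}^{2^s}$.

\section{Zeros of Dirichlet $L$-functions}\label{sec zeros}
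Let $Q$ be large. Let $\mc Z(Q)$ be the multiset of zeros $\rho$ with $\Re\rho\ge1/2$ and $|\Im\rho|\le Q$ of all the functions $L(s,\chi)$, where $\chi$ is primitive of conductor $q_\chi\le Q$. Each zero comes with its character $\chi_\rho$ and the sign $\eps_\rho=-1$. We form $\mc Z^+(Q)$ by adjoining the pole $\rho=1$, with the trivial character and the sign $+1$. The following facts are classical; see~\cite[\S6]{Bom87}, and also~\cite{Gal70} and~\cite[Theorem 5.28]{IK04}.

\begin{lemma}\label{classical}
There are absolute constants $C_0\ge1$ and $0<c_0<1$ such that the following hold.
\begin{enumerate}[(i)]
\item For $1/2\le\sigma\le1$, the number of $\rho\in\mc Z(Q)$ with $\Re\rho\ge\sigma$ is $O(Q^{C_0(1-\sigma)})$.
\item At most one $\rho\in\mc Z(Q)$ has $\Re\rho>1-c_0/\log Q$. If there is one, we call it the \emph{exceptional zero} $\beta_1$. It is real, its character is real, and $1-\beta_1\gg1/q_1$, where $q_1$ is the conductor.
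\item (repulsion) Put $\lambda=(1-\beta_1)\log Q$, or $\lambda=1$ if there is no exceptional zero. Then every non-exceptional $\rho\in\mc Z(Q)$ has $1-\Re\rho\gg\log(e/\lambda)/\log Q$.
\end{enumerate}
\end{lemma}

We also need the explicit formula~\cite[Proposition 5.25]{IK04}, in the form given in~\cite[Proposition 3.3]{Wan20}. If $\chi$ is primitive, $q_\chi\le Q$ and $x\ge Q^4$, then
\begin{equation}\label{explicit}
\sum_{n\le x}\Lambda(n)\chi(n)=\sum_{\rho\in\mc Z^+(Q),\ \chi_\rho=\chi}\eps_\rho\frac{x^\rho}\rho+O\Big(\frac{x\log^2x}Q\Big).
\end{equation}
For $x\ge1$ and $y\in\hZ$ define
$$Z_Q(x,y):=\sum_{\rho\in\mc Z^+(Q)}\eps_\rho\overline{\chi_\rho}(y)x^{\rho-1}.$$
This is real, since $\mc Z(Q)$ is closed under conjugation. The next lemma is the analogue of~\cite[Proposition 3.4]{Wan20}.

\begin{lemma}\label{zero sum}
There is an absolute constant $C_2\geq1$ such that, for $x\ge Q^{C_2}$, the sum of $x^{\Re\rho-1}$ over the non-exceptional $\rho\in\mc Z(Q)$ is at most $\lambda/10$. Consequently
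$$\sum_{\rho\in\mc Z^+(Q)}x^{\Re\rho-1}\le3\qquad\text{and}\qquad Z_Q(x,y)\ge\lambda/3.$$
\end{lemma}
\begin{proof}
Write $x=Q^{2C_0+A}$. By (i) and partial summation, $\sum_\rho Q^{2C_0(\Re\rho-1)}\ll1$. By (iii), each non-exceptional zero has $Q^{A(\Re\rho-1)}\le(\lambda/e)^{cA}$ with $c>0$ absolute. The first claim follows when $A$ is large. For the last claim, note that $1-x^{\beta_1-1}\ge1-e^{-\lambda}\ge\lambda/2$ if $\beta_1$ exists.
\end{proof}

\section{Major arc estimates}\label{sec major}
Here and in Section~\ref{sec proof} we suppose that
\begin{equation}\label{range}
\log Q\ge B^3,\qquad Q^{B^{12}}\le N\le Q^{B^{15}},
\end{equation}
and we set $K=Q^{1/B^2}$, $D=Q^{B^{10}}$ and $I=(\sqrt N,N]$.

\begin{lemma}\label{extrapolation}
There are $O(B\log Q)$ points $\alpha_j\in[B^{-9},1/(100k)]$ and real weights $\eta_j$, with $\Theta:=\sum_j|\eta_j|\le Q^{4/B^3}$, such that every function $h$ holomorphic near the disc $|z|\le1/(4k)$ satisfies
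$$\Big|\sum_j\eta_jh(\alpha_j)-h(0)\Big|\le Q^{-B}\max_{|z|\le1/(4k)}|h(z)|.$$
\end{lemma}
\begin{proof}
Let $m=\lceil B\log Q\rceil$, $\kappa=B^{-4}$ and $b=1/(100k)$. Transplant the Chebyshev polynomial of degree $m$ from $[-1,1]$ to $[\kappa^2b,b]$, and let $\alpha_0,\dots,\alpha_m$ be the points where it equals $\pm1$. Let $\eta_j$ be the Lagrange weights, so that $\sum\eta_jh(\alpha_j)=h(0)$ when $h$ is a polynomial of degree at most $m$. The $\eta_j$ alternate in sign. Hence $\Theta$ is the absolute value of the transplanted polynomial at $0$, and
$$\Theta\le\Big(\frac{1+\kappa}{1-\kappa}\Big)^m\le e^{3\kappa m}\le Q^{4/B^3}.$$
On $[0,b]$, a general $h$ differs from its Taylor polynomial of degree $m$ by at most $25^{-m}\max|h|$. Since $25^{-m}\Theta\le Q^{-B}$, the lemma follows.
\end{proof}

By (\ref{range}), $\log K\ge(\log Q)^{1/3}\ge B$. We shall therefore use, often without comment, that
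\begin{equation}\label{small}
\Theta^{O(k)}(B\log N)^{\exp(O(k))}\le K^{1/10}.
\end{equation}
For $\alpha>0$ and $y\in\hZ$ let
\begin{equation}\label{euler}
\Lambda_\alpha(y):=\zeta(1+\alpha)\prod_{p\mid y}(1-p^{-\alpha})=\prod_p\Big(1-\frac{c_p(y)}{p^{1+\alpha}-1}\Big).
\end{equation}
Then $0\le\Lambda_\alpha\le\zeta(1+\alpha)$, and at $\alpha=0$ the factor at $p$ becomes $\frac p{p-1}1_{p\nmid y}$. Our approximant is
$$\Lambda^\sharp(n):=Z_Q(n,n)\sum_j\eta_j\Lambda_{\alpha_j}(n)\qquad(n\in I).$$
By Lemma~\ref{zero sum}, $\Lambda^\sharp\ll\Theta B^9$ on $I$. This section is devoted to the following estimate.

\begin{prop}[Major arc estimate]\label{major}
We have $\|(\Lambda-\Lambda^\sharp)1_I\|_{U^2}\le Q^{-1/40}$.
\end{prop}

We first replace $\Lambda_\alpha$ by the periodic function $\Lambda_\alpha^D(y):=\zeta(1+\alpha)\sum_{\ell\mid y,\,\ell\le D}\mu(\ell)\ell^{-\alpha}$.

\begin{lemma}\label{truncation}
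Let $\alpha\ge B^{-9}$, and let $\|\cdot\|_k$ be the normalised $L^k$ norm on either $[N]$ or $\hZ$. Then $\|\Lambda_\alpha-\Lambda_\alpha^D\|_k\le Q^{-B/3}$ and $\|\Lambda_\alpha^D\|_k\le Q$.
\end{lemma}
\begin{proof}
Put $\gamma=B^{-9}/2$ and $\sigma(y)=\prod_{p\mid y}(1+p^{-\gamma})$. Then $|\Lambda_\alpha^D|\le\zeta(1+\alpha)\sigma$ and $|\Lambda_\alpha-\Lambda_\alpha^D|\le\zeta(1+\alpha)D^{-\gamma}\sigma$, where $D^\gamma=Q^{B/2}$. In both spaces the multiples of $\ell$ have measure at most $1/\ell$. So $\|\sigma\|_k^k\le\prod_p(1+2^kp^{-1-\gamma})\le\zeta(1+\gamma)^{2^k}\le K$.
\end{proof}

For primitive $\chi$ and $(a,q)=1$, put $A_\chi(a/q)=0$ if $q_\chi\nmid q$, and otherwise
$$A_\chi(a/q):=\frac1{\varphi(q)}\sum_{b\bmod q,\ (b,q)=1}\overline\chi(b)e(-ab/q).$$
The usual bound for Gauss sums gives $A_\chi(a/q)\ll q^{-1/3}$. We also write
$$W_{\chi,q}(\alpha):=(q/q_\chi)^{-\alpha}\prod_{p\mid q}\frac{1-p^{-1}}{1-p^{-1-\alpha}},\qquad J_\rho(\delta):=\int_Ix^{\rho-1}e(-\delta x)\,dx.$$

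\begin{lemma}\label{model transform}
If $\theta=a/q+\delta$ with $(a,q)=1$, $q\le QD$ and $|\delta|\le N^{-1/2}$, then
$$\widehat{\Lambda^\sharp1_I}(\theta)=\sum_{\rho\in\mc Z^+(Q)}\eps_\rho A_{\chi_\rho}(a/q)J_\rho(\delta)\sum_j\eta_jW_{\chi_\rho,q}(\alpha_j)+O(N/Q).$$
If $\theta$ has no such representation, then $\widehat{\Lambda^\sharp1_I}(\theta)\ll N/Q$.
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{coefficient}
\int_{\hZ}\overline\chi(y)\Lambda_\alpha(y)e(-ay/q)\,dy=A_\chi(a/q)W_{\chi,q}(\alpha).
\end{equation}
By (\ref{euler}), the integral is a product of local integrals, and at $\alpha=0$ this product is $A_\chi(a/q)$. If $p\mid q_\chi$, the local integral vanishes unless $p$ divides $q$ and $q_\chi$ to the same power, and it depends on $\alpha$ only through the factor $(1-p^{-1-\alpha})^{-1}$. If $p\nmid q_\chi$, it is $1$, $-1/(p^{1+\alpha}-1)$ or $0$ according as $p\nmid q$, $p\,\|\,q$ or $p^2\mid q$. This proves (\ref{coefficient}).

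By Lemma~\ref{truncation}, replacing each $\Lambda_{\alpha_j}$ by $\Lambda_{\alpha_j}^D$ changes the Fourier transform by $O(N/Q)$. The function $\overline\chi\Lambda_\alpha^D$ is a combination of the characters $e(a'n/q')$ with $q'\le QD$. By the same lemma, its coefficients agree with (\ref{coefficient}) to within $Q^{-B/3}$. At most one of the fractions $a'/q'$ lies within $N^{-1/2}$ of $\theta$. By partial summation, the others contribute $(QD)^{O(1)}N^{1/2}$ in total. For the remaining fraction, $\sum_{n\in I}n^{\rho-1}e(-\delta n)=J_\rho(\delta)+O(N^{1/2})$. Since $|\mc Z^+(Q)|\le Q^{O(1)}$, all these errors are acceptable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{major}]
Put $f=(\Lambda-\Lambda^\sharp)1_I$ and $Q_0=Q^{1/4}$. Suppose first that $\theta=a/q+\delta$ with $(a,q)=1$, $q\le Q_0$ and $|\delta|\le Q_0/N$. Expanding $e(-an/q)$ in Dirichlet characters gives
$$\widehat{\Lambda1_I}(\theta)=\sum_{\chi:\ q_\chi\mid q}A_\chi(a/q)\sum_{n\in I}\Lambda(n)\chi(n)e(-\delta n)+O(q\log^2N).$$
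We insert (\ref{explicit}) by partial summation and integrate the explicit terms by parts, as in~\cite[Lemma 4.3]{Wan20}. The result is
$$\widehat{\Lambda1_I}(\theta)=\sum_{\rho\in\mc Z^+(Q)}\eps_\rho A_{\chi_\rho}(a/q)J_\rho(\delta)+O(Q_0^2Q^{-1}N\log^2N).$$
If $q_\chi\mid q$, then $W_{\chi,q}(0)=1$ and $|W_{\chi,q}(z)|\le q^2$ for $|z|\le1/4$. Lemmas~\ref{extrapolation} and~\ref{model transform} now give $\widehat f(\theta)\ll NQ^{-1/2}\log^2N$.

For any other $\theta$, Dirichlet's approximation theorem and Vinogradov's estimate~\cite[Theorem 13.6]{IK04} give $\widehat{\Lambda1_I}(\theta)\ll NQ_0^{-1/2}\log^4N$. To treat $\Lambda^\sharp$, we claim that
$$J_\rho(\delta)\ll N^{(\Re\rho-1)/2}\cdot N(1+N|\delta|)^{-1/2}.$$
Indeed, on a subinterval of $[X,2X]$ the integral of $x^{i\Im\rho}e(-\delta x)$ is $O((X/|\delta|)^{1/2})$. This follows from the first derivative test and the trivial bound if $|\Im\rho|\le X|\delta|$, and from the second derivative test otherwise. The weight $x^{\Re\rho-1}$ is monotone, so the claim follows by summing dyadically. For real $\alpha\geq0$ and $q_\chi\mid q$ we have $0\le W_{\chi,q}(\alpha)\le1$. Thus Lemmas~\ref{zero sum} and~\ref{model transform} give $\widehat{\Lambda^\sharp1_I}(\theta)\ll\Theta NQ_0^{-1/3}$.

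Hence $\widehat f(\theta)\ll NQ^{-1/14}$ for all $\theta$. Since $|f|\le K$, Parseval's identity gives $\|f\|_{U^2}^4\ll Q^{-1/7}K^2$.
\end{proof}

\section{Degree lowering}\label{sec lowering}
This section is independent of the previous two. Here $K\ge\log N$ is arbitrary, and $I$ is any subinterval of $[N]$.

\begin{prop}\label{lowering}
The following holds if $C_1$ is sufficiently large. Let $f$ be supported on $I$, with $|f|\le K$, and suppose that
$$f=1_I\sum_j\lambda_j\,a_j*b_j+f_1+f_2,\qquad\sum_j|\lambda_j|\le K,\qquad\E_{G}|f_1|\le K^{-B},\qquad\|f_2\|_{U^k}\le K^{-B}.$$
Here $a_j$ and $b_j$ are $1$-bounded and supported on $[M_j]$ and $[L_j]$, with $M_j,L_j\ge K^B$ and $M_jL_j\le4N$. If $\|f\|_{U^k}\ge1/K$, then $\|f\|_{U^2}\ge K^{-B}$.
\end{prop}

We lower the degree one step at a time. Fix $1\le r\le k-2$ and put $s=r+1$. Lengths $L$ are always positive integers at most $8N$. We write $K^*$ for any quantity of the form $K^{\exp(O(k^2))}$, and $X\lesssim Y$ for $X\le K^*Y$. A subset is \emph{dense} if its density is $\gtrsim1$. An exponent may thus be multiplied by $\exp(O(k^2))$ a bounded number of times, or by $\exp(O(k))$ up to $k$ times.

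We often use the following \emph{covering principle}. If a random subset of a finite set $S$ contains each point with probability at least $\delta$, then $O(\delta^{-1}\log(2|S|))$ of its instances cover $S$. This follows by taking independent samples.

\begin{definition}
Let $S$ be a subset of $\Z^r$ or $G^r$. A function $\theta:S\to\T$ is \emph{$(K,\eps)$-degenerate} if there are sets $E_i(h)\subset\T$ of size at most $K$, with $E_i(h)$ independent of $h_i$, such that
$$\theta(h)\in E_1(h)+\dots+E_r(h)+[-\eps,\eps]\qquad(h\in S).$$
It is \emph{$K$-degenerate} if this holds with $\eps=0$. A function on $G^r$ is \emph{$(K,L)$-trivial} if, viewed on $\Z^r$, it is $(K,1/L)$-degenerate on $[L]^r$.
\end{definition}

These properties are immediate from the definition.
\begin{itemize}
\item When degenerate functions are added, the values of $K$ multiply and the values of $\eps$ add.
\item For $A\ge1$, we may divide $\eps$ by $A$ at the cost of multiplying $K$ by $O(A)$.
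\item A function which is $(K,\eps)$-degenerate on each of $A$ sets is $(AK,\eps)$-degenerate on their union.
\item Degeneracy is preserved by substitutions which act on each coordinate separately.
\item A $(K,\eps)$-degenerate function is $(1,\eps)$-degenerate on a subset of relative density at least $K^{-r}$.
\end{itemize}

For $\xi:G^r\to\widehat G$ and $a\in\Z$, let $T_{0,a}\xi=a\xi$. For $1\le i\le r$, let $T_{i,a}\xi$ be obtained by multiplying the $i$th argument of $\xi$ by $a$. These operators are additive in $\xi$, they commute, and $T_{i,ab}=T_{i,a}T_{i,b}$. We put $T_{\mathbf a}=\prod_{i=0}^rT_{i,a_i}$ for $\mathbf a=(a_0,\dots,a_r)$, and $T_m=\prod_{i=0}^rT_{i,m}$ for $m\in\Z$. Thus $T_m\xi(h)=m\xi(mh)$.

\begin{definition}
A function $\xi:G^r\to\widehat G$ is \emph{$K$-multiadditive} if the following functions are $K$-degenerate on $G^r$:
\begin{enumerate}[(M1)]
\item $\xi(\cdot+t)-\xi$, for every $t\in G^r$;
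\item $T_{i,a+b}\xi-T_{i,a}\xi-T_{i,b}\xi$, for all $i$ and all $a,b\in\Z$.
\end{enumerate}
A \emph{$\xi$-dual function} is a function on $G$ of the following form, where $c$ and the $f_\omega$ are $1$-bounded:
$$F(y)=\E_{h\in G^r}\,c(h)e(-\xi(h)y)\prod_{\omega\in\{0,1\}^r\setminus\{0\}}f_\omega(y+\omega\cdot h).$$
\end{definition}

The operators $T_{i,a}$ preserve both $K$-degeneracy and $K$-multiadditivity, however large $a$ is. A sum of $A$ functions which are $K$-multiadditive is $K^A$-multiadditive.

\begin{lemma}\label{existence}
If $f$ is $1$-bounded on $G$ and $\|f\|_{U^{r+2}}\ge1/K$, then there are a $K^*$-multiadditive $\xi$ and a $\xi$-dual function $F$ with $|\E_yf(y)F(y)|\gtrsim1$.
\end{lemma}
\begin{proof}
Since $\|f\|_{U^{r+2}}^{2^{r+2}}=\E_h\|\partial_hf\|_{U^2}^4$, there is a function $\xi_0$ on a dense set $S\subset G^r$ such that $|\E_y\partial_hf(y)e(-\xi_0(h)y)|\gtrsim1$ for $h\in S$. It suffices to find a $K^*$-multiadditive $\xi$ which equals $\xi_0$ on a dense subset of $S$. We then take $f_\omega=\mc C^{|\omega|}f$ and choose $c$ suitably.

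On a line $\ell$ in direction $i$ we have $\partial_hf=\partial_{h_i}g_\ell$ with $g_\ell$ being $1$-bounded. By~\cite[Proposition 6.1]{Gow01}, the graph of $\xi_0$ over any dense subset of $\ell$ contained in $S$ has $\gtrsim N^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality~\cite{TV06}, it has a dense subset $\Gamma_\ell\subset G\times\widehat G$ with $|3\Gamma_\ell-2\Gamma_\ell|\lesssim N$. As $\Gamma_\ell$ is a graph, each fibre of $2\Gamma_\ell-2\Gamma_\ell$ over a point of $G$ then has size $\lesssim1$. We do this for $i=1,\dots,r$ in turn, discarding the lines on which the current set is sparse. Each step raises the density to a bounded power. So we may assume that $S$ is dense and that the bound on fibres holds on every axis-parallel line.

Form a bipartite graph on two copies of $G^r$, joining $h$ to $z$ if $(z_1,\dots,z_i,h_{i+1},\dots,h_r)\in S$ for $0\le i\le r$. This graph is dense by (\ref{box}). Fix $t$. If $(h,h+t)$ is an edge, then $\xi_0(h+t)-\xi_0(h)$ is a sum of $r$ differences. The $i$th of them lies in the fibre of $\Gamma_\ell-\Gamma_\ell$ over $t_i$, for a line $\ell$ which does not depend on $h_i$. Hence $\xi_0(h+t)-\xi_0(h)$ is $K^*$-degenerate on the set of such $h$.

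By the lemma on paths of length three~\cite[Corollary 6.20]{TV06}, there are dense sets $S',S''$ such that each point of $S'$ is joined to each point of $S''$ by $\gtrsim N^{2r}$ paths of length three. In particular $S'\subset S$, and any two points of $S'$ are joined by $\gtrsim N^{5r}$ walks of length six. Fix $t$ and choose $t^{(1)},\dots,t^{(5)}\in G^r$ at random. For each $h\in S'\cap(S'-t)$, the sequence $h,h+t^{(1)},\dots,h+t^{(5)},h+t$ is a walk with probability $\gtrsim1$. On the set of $h$ for which it is a walk, $\xi_0(h+t)-\xi_0(h)$ is a sum of six degenerate functions. By the covering principle, this difference is $K^*$-degenerate on all of $S'\cap(S'-t)$.

Now cover $G^r$ by $\lesssim1$ translates $S'+\tau_j$, with $\tau_1=0$. Put $\xi(h)=\xi_0(h-\tau_j)$, where $j$ is least with $h\in S'+\tau_j$. Then (M1) follows on splitting according to the indices attached to $h$ and $h+t$.

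For (M2), the case $i=0$ is clear, so by symmetry let $i=1$ and write $h=(x,h')$. Choose $\tau\in G^{r-1}$ and $u_1,\dots,u_4\in G$ at random, subject to $u_1+u_4=u_2+u_3$. For each $h$, the points
$$((a+b)x+u_1,h'+\tau),\quad(ax+u_2,h'+\tau),\quad(bx+u_3,h'+\tau),\quad(u_4,h'+\tau)$$
form a uniformly random additive quadruple on a uniformly random line. So they all lie in $S'$ with probability $\gtrsim1$. When they do, the sum of the values of $\xi$ at these points, with signs $+,-,-,+$, lies in a set of size $\lesssim1$ which is independent of $x$. The fourth value is also independent of $x$. By (M1), the first three differ from $T_{1,a+b}\xi(h)$, $T_{1,a}\xi(h)$ and $T_{1,b}\xi(h)$ by $K^*$-degenerate functions of $h$. The covering principle gives (M2).
\end{proof}

In the next three lemmas, $\xi$ is $K$-multiadditive and $F$ is $\xi$-dual.

\begin{lemma}\label{spreading}
\begin{enumerate}[(i)]
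\item If $\xi$ is $(K,\eps)$-degenerate on a set $S\subset[-KL,KL]^r$ with $|S|\ge L^r/K$, then it is $(K^*,\eps)$-degenerate on $[-KL,KL]^r$.
\item Let $0<|a_i|\le K$ for $0\le i\le r$. If one of $\xi$ and $T_{\mathbf a}\xi$ is $(K,L)$-trivial, then the other is $(K^*,L)$-trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), cover the box by $\lesssim1$ translates of $S$ and use (M1). If $\xi$ is trivial, then (i) shows that $T_{\mathbf a}\xi$ is trivial. Conversely, suppose that $T_{\mathbf a}\xi$ is trivial, and replace each set $E_i$ by its preimage under multiplication by $a_0$. This shows that $\xi$ is $(K^2,1/L)$-degenerate on $\{(a_1g_1,\dots,a_rg_r):g\in[L]^r\}$, and (i) applies.
\end{proof}

\begin{lemma}\label{frequencies}
Let $x\in G$ and $m\in\Z$. Let $b$ be $1$-bounded and supported on $[L]$, and suppose that $|\sum_nb(n)F(x+mn)|\ge L/K$.
\begin{enumerate}[(i)]
\item There is a $K$-degenerate function $\kappa$ on a dense set $S\subset[-L,L]^r$ such that
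$$\Big|\sum_n\partial_gb(n)\,e\big(-(T_m\xi(g)+\kappa(g))n\big)\Big|\gtrsim L\qquad(g\in S).$$
\item If $T_m\xi$ is $(K,L)$-trivial, then $\|b\|_{U^s[L]}\gtrsim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the definition of $F$, replace $h$ by $h+mg$, average over $g\in[L]^r$, and fix a suitable $h$. With $\theta(g)=m\xi(h+mg)$ and some $1$-bounded functions $f'_\omega$, we obtain
$$\E_{g\in[L]^r}\Big|\sum_nb(n)e(-\theta(g)n)\prod_{\omega\ne0}f'_\omega(n+\omega\cdot g)\Big|\ge L/K.$$
Substitute $n'=n+g_1\in[2L]$. The factors with $\omega_1=1$ are now independent of $g_1$, and we remove them by Cauchy--Schwarz, duplicating $g_1$. Fix a suitable value of the duplicate $g_1'$, and rename $g_1-g_1'$ as $g_1$. We get an inequality of the same shape, in which $b$ and the remaining $f'_\omega$ are replaced by their derivatives $\partial_{g_1}$, and $\theta$ by $\theta(g_1+g_1',\dots)-\theta(g_1',\dots)$. Repeating this for $g_2,\dots,g_r$ gives $g'\in[L]^r$ with
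$$\E_{g\in[L]^r-g'}\Big|\sum_n\partial_gb(n)e(-\theta'(g)n)\Big|\gtrsim L,$$
where $\theta'(g)$ is $\theta(g+g')$ plus terms each omitting a coordinate of $g$. By (M1), $\theta'-T_m\xi$ is $K$-degenerate. This proves (i).

For (ii), Lemma~\ref{spreading}(i) shows that $\theta'$ is $(K^*,1/L)$-degenerate on $S$. Reduce the tolerance $1/L$ by a sufficiently large factor $K^*$ and pass to a dense subset of $S$. We may then replace $\theta'$ in (i) by $\sum_i\theta_i$, with $\theta_i(g)$ independent of $g_i$. So, for some $1$-bounded $c$ supported on $[-L,L]^r$,
$$\Big|\sum_{n,g}c(g)\,\partial_gb(n)\prod_ie(-\theta_i(g)n)\Big|\gtrsim L^{r+1}.$$
Every factor other than $\mc C^rb(n+\Sigma g)$ omits one of the $s$ variables $n,g_1,\dots,g_r$. Now apply (\ref{box}) in the group $\Z/4sL\Z$.
\end{proof}

The next lemma is the heart of the matter. It says that if $F$ behaves alike along many dilates, then $\xi$ is locally trivial.

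\begin{lemma}\label{key}
There is an absolute constant $C_3$ such that the following holds for integers $V\ge K^{\exp(C_3k^2)}$. Let $x\in G$ and $m_0,u\in\Z$, and put $m(v)=m_0+u\Sigma v$ for $v\in[V]^s$. Let $b_v(n)=\prod_{a=1}^sb_a(v,n)$, where $b_a$ is $1$-bounded, supported on $n\in[L]$, and independent of $v_a$. If
$$\E_{v\in[V]^s}\Big|\sum_nb_v(n)F(x+m(v)n)\Big|\ge L/K,$$
then $T_u\xi$ is $(V^*,L)$-trivial, where $V^*=V^{\exp(O(k^2))}$.
\end{lemma}

Its proof needs an identity for permanents, which comes from inverting an inclusion matrix of Gottlieb~\cite{Got66}. Given nonzero integers $z_1,\dots,z_{2s-1}$ and a set $J\subset[2s-1]$ of size $j\le s$, put
$$P(J):=\sum_\pi\prod_{i=0}^{j-1}T_{i,z_{\pi(i)}},$$
where $\pi$ runs over the bijections $\{0,\dots,j-1\}\to J$. Thus $P(\emptyset)$ is the identity.

\begin{lemma}\label{permanent}
Let $z=z_1\cdots z_{2s-1}$. The operator $(1!\,2!\cdots s!)\,T_z$ is a sum of at most $4^{s^2}$ operators $T_{\mathbf a}P(J)$, with $|J|=s$ and $0<|a_i|\le s^{s^2}z^2$.
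\end{lemma}
\begin{proof}
Let $1\le j\le s$ and $A\subset\Omega\subset[2s-1]$, with $|A|=j-1$ and $|\Omega|=2j-1$. For a set $S$ write $y_S=\prod_{l\in S}T_{j-1,z_l}$. For subsets $A',J$ of $\Omega$ of sizes $j-1$ and $j$, put
$$X(A')=y_{\Omega\setminus A'}P(A'),\qquad Y(J)=y_{\Omega\setminus J}P(J).$$
Expanding the permanent along its last row gives $Y(J)=\sum_{l\in J}X(J\setminus\{l\})$. Let $X_i$ be the sum of $X(A')$ over $|A'\setminus A|=i$, and let $Y_i$ be the sum of $Y(J)$ over $|J\setminus A|=i$. Then $Y_i=iX_i+(j-i+1)X_{i-1}$ for $1\le i\le j$, and $X_j=0$. Hence, by telescoping,
$$j!\,X(A)=\sum_{i=1}^j(-1)^{i-1}(i-1)!\,(j-i)!\,Y_i.$$
Multiply by $y_Ay_{[2s-1]\setminus\Omega}$. This expresses $j!\,T_{j-1,z}P(A)$ as a sum of at most $4^s$ terms $c\,T_{j-1,z'}P(J)$, with $|J|=j$, $0<|c|\le s^s$ and $z'\mid z^2$. Apply this for $j=1,\dots,s$ in turn, and absorb the integer coefficients into $a_0$.
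\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Until the last paragraph, all bounds are independent of $V$. Apply Lemma~\ref{frequencies}(i) for a dense set of $v$. With $\theta(v,g)=T_{m(v)}\xi(g)+\kappa_v(g)$, we get
$$\E_{g\in[-L,L]^r}\E_{n\in[L]}\E_{v}\,c(v,g)e(-\theta(v,g)n)\prod_a\partial_gb_a(v,n)\gtrsim1,$$
where $c$ is $1$-bounded and vanishes unless $\kappa_v(g)$ is defined. By (\ref{box}) in $v$ and H\"older's inequality,
$$\E_{v,v'}\E_g\prod_\omega|c(v^\omega,g)|\cdot\Big|\E_{n\in[L]}e\Big(-n\sum_\omega(-1)^{|\omega|}\theta(v^\omega,g)\Big)\Big|\gtrsim1.$$
Sum the geometric series. For a dense set of pairs $(v,v')$, the function
\begin{equation}\label{alternating}
\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}T_{m(v^\omega)}\xi
\end{equation}
is therefore $(K^*,1/L)$-degenerate on a dense subset of $[-L,L]^r$. It is $K^*$-multiadditive, so it is $(K^*,L)$-trivial by Lemma~\ref{spreading}(i).

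Put $w=v'-v$, so that $m(v^\omega)=m(v)+\sum_a\omega_auw_a$. By $\exp(O(k\log k))$ applications of (M2), the function $T_{m(v^\omega)}\xi$ differs by a $K^*$-degenerate function from
$$\prod_{i=0}^r\Big(T_{i,m(v)}+\sum_{a=1}^s\omega_aT_{i,uw_a}\Big)\xi.$$
On expanding this product and summing with signs over $\omega$, only the terms involving every $\omega_a$ survive. There are exactly $s$ factors. So, up to sign and a $K^*$-degenerate function, (\ref{alternating}) equals
$$\Pi(w):=\sum_\pi\prod_{i=0}^rT_{i,w_{\pi(i)}}T_u\xi,$$
where $\pi$ runs over the bijections $\{0,\dots,r\}\to[s]$. We conclude that $\Pi(w)$ is $(K^*,L)$-trivial for all $w$ in a dense set $\mc W\subset[-V,V]^s$. Also, by (M2), $\Pi(w)$ is additive in each $w_a$ up to $K^*$-degenerate functions.

For each $s$-element set $J\subset[2s-1]$, choose $t_J\in[-2V,2V]^s$ independently at random. Let $\mc Y$ be the set of $y\in[V]^{2s-1}$ such that $y_J+t_J\in\mc W$ for all $J$, where $y_J=(y_l)_{l\in J}$. There are at most $4^s$ sets $J$, so each $y$ lies in $\mc Y$ with probability $\gtrsim1$. Fix the $t_J$ so that $\mc Y$ is dense. By (\ref{box}), a dense set of pairs $(y,y')$ have all $y^\omega\in\mc Y$. The proportion of pairs which agree in some coordinate is at most $2s/V$. So, if $C_3$ is large, we can choose such a pair with all $z_l:=y_l'-y_l$ nonzero. By additivity, $P(J)T_u\xi=\Pi(z_J)$ is an alternating sum of the $2^s$ functions $\Pi(y_J^\omega+t_J)$, up to a $K^*$-degenerate function. It is therefore $(K^*,L)$-trivial for every $J$.

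Finally, $|z|\le V^{2s}$. Lemmas~\ref{permanent} and~\ref{spreading}(ii) show that $(1!\cdots s!)T_zT_u\xi$ is $(V^*,L)$-trivial. One more application of Lemma~\ref{spreading}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lowering}]
We show that $\|f\|_{U^{r+2}}\ge1/K$ implies $\|f\|_{U^{r+1}}\gtrsim1$, assuming the hypotheses only with a sufficiently large $K^*$ in place of $K^B$. The proposition follows by applying this $k-2$ times, since $\exp(O(k^2))^k\le B$ when $C_1$ is large.

Lemma~\ref{existence}, applied to $f/K$, gives $\xi$ and $F$ with $|\E fF|\gtrsim1$. In particular $\E|F|^2\gtrsim1$. Clearly $|\E f_1F|\le\E|f_1|$. A Fourier coefficient is bounded by the $U^2$ norm, so H\"older's inequality and the Gowers--Cauchy--Schwarz inequality give $|\E f_2F|\le\|f_2\|_{U^{r+2}}\le\|f_2\|_{U^k}$. Thus $f_1$ and $f_2$ are negligible.

The Fourier coefficients of $1_I$ on $G$ have $\ell^1$ norm $O(\log N)$. Moreover, the product of $F$ with a character is $\xi$-dual, since $e(\theta y)=e(\theta(y+h_1))e(-\theta h_1)$. So there are a $\xi$-dual function $F'$ and an index $j$, which we drop from the notation, such that
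$$\Big|\sum_{m\in[M]}\sum_{n\in[L]}a(m)b(n)F'(mn)\Big|\gtrsim N.$$
Hence $ML\gtrsim N$, and $|\sum_nb(n)F'(mn)|\gtrsim L$ for all $m$ in a dense set $\mc M\subset[M]$.

\emph{Step 1: local triviality.} Let $V_1$ be a sufficiently large $K^*$, put $U=\lfloor M/V_1\rfloor\geq1$, and let $u\in[U]$. By averaging over $m_0\in[-sM,M]$, we find $m_0$ such that $m_0+u\Sigma v\in\mc M$ for a dense set of $v\in[V_1]^s$. The density does not depend on $V_1$. Lemma~\ref{key} shows that $T_u\xi$ is $(K^*,L)$-trivial. For a dense set of $x\in G$ we have $\sum_{n\in[L]}|F(x+un)|^2\gtrsim L$. For these $x$, Lemma~\ref{frequencies}(ii) with $b(n)=\overline{F(x+un)}1_{[L]}(n)$ gives
\begin{equation}\label{local}
\|F(x+u\,\cdot)1_{[L]}\|_{U^s[L]}\gtrsim1.
\end{equation}

\emph{Step 2: short progressions.} Let $V_2\le L$ be chosen later, put $W=\lfloor L/V_2\rfloor$, and define
$$\mc Q(x,d):=\E_{v,v'\in[V_2]^s}\prod_\omega\mc C^{|\omega|}F(x+d\,\Sigma v^\omega)\ge0.$$
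The bounds in this step do not depend on $V_2$. We claim that $\E_x\mc Q(x,uw)\gtrsim1$ for all $u\in[U]$ and $w\in[W]$.

Let $x$ satisfy (\ref{local}). In the sum defining that norm, fix the base point $n_0\in[L]$, and remove the cutoff $1_{[L]}(n_0+\Sigma h)$ by Fourier inversion. This gives
$$\Big|\sum_{h\in\Z^s}F(x+u(n_0+\Sigma h))\prod_ab_a(h)\Big|\gtrsim L^s,$$
where $b_a$ is $1$-bounded and independent of $h_a$, and the product vanishes outside $[-L,L]^s$. Replace $h$ by $h+wv$, average over $v\in[V_2]^s$, and apply (\ref{box}). We find that $\mc Q(x+u(n_0+\Sigma h),uw)\gtrsim1$ for a dense set of $h\in[-2L,L]^s$. Hence $\sum_{|n|\le3sL}\mc Q(x+un,uw)\gtrsim L$, and the claim follows on summing over $x$.

The equation $uw=u'w'$ has $O(UW\log N)$ solutions. By Cauchy--Schwarz, the products $uw$ thus form a dense subset of $[UW]$, and so $\E_{d\in[UW]}\E_x\mc Q(x,d)\gtrsim1$.

\emph{Step 3: global triviality.} Fix suitable $x$ and $v'$ in the last average. Each factor with $\omega\ne0$ omits a coordinate of $v$. So the hypothesis of Lemma~\ref{key} holds with $m(v)=\Sigma v$ and length $UW$. Taking $V_2$ to be a sufficiently large $K^*$, we deduce that $\xi$ is $(K^*,UW)$-trivial. As $UW\gtrsim N$, Lemma~\ref{spreading}(i) shows that $\xi$ is $(K^*,N)$-trivial. Now Lemma~\ref{frequencies}(ii), with $b=f/K$, $x=0$ and $m=1$, gives $\|f\|_{U^{r+1}}\gtrsim1$.
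\end{proof}

\section{Proving the main result}\label{sec proof}
We return to the parameters of Section~\ref{sec major}.

\begin{prop}\label{uniform}
We have $\|(\Lambda-\Lambda^\sharp)1_I\|_{U^k}\le1/K$.
\end{prop}

To apply Proposition~\ref{lowering}, we must make the structured terms bilinear. We do so by inserting a prime factor, a device familiar from K\'atai's criterion~\cite{Kat86}. Let $P=Q^{B^{11}}$, let $\mc P$ be the set of primes in $(P,2P]$, and put
$$\nu(n):=\E_{p\in\mc P}\,p1_{p\mid n}.$$
Note that $\nu\ll\log N$ on $[N]$.

\begin{lemma}\label{nu}
For every interval $J\subset[N]$ we have $\|(\nu-1)1_J\|_{U^k}\le P^{-2^{-k-1}}$.
\end{lemma}
\begin{proof}
Since $\nu-1=\E_pc_p$, the $2^k$th power of the norm is an average, over tuples $(p_\omega)$, of normalised sums of $\prod_\omega c_{p_\omega}(x+\omega\cdot h)$ over a convex region in $[-N,N]^{k+1}$. The summand has period and size at most $(2P)^{2^k}$. As $N\ge P^B$, we may replace it by its mean value with an error $O(1/P)$.

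The mean factorises over the distinct primes in the tuple. A prime which occurs once contributes $0$. A prime which occurs $j\ge2$ times contributes at most $4(2P)^{j-2}$ in absolute value, because the forms $x+\omega\cdot h$ are pairwise independent modulo that prime. So a tuple with $i$ distinct primes has mean at most $4^i(2P)^{2^k-2i}$. The proportion of such tuples is at most $2^{k2^k}|\mc P|^{i-2^k}$. The total is at most $O(2^k\log P)^{2^k}/P$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
On $I$, Vaughan's identity reads $\Lambda=\Lambda_{\rm I}+\Lambda_{\rm II}$, where
$$\Lambda_{\rm I}(n)=\sum_{\ell\mid n,\ \ell\le Q^2}(a_\ell+a'_\ell\log n),\qquad\Lambda_{\rm II}=(\mu1_{>Q})*((\Lambda1_{>Q})*1),$$
and $a_\ell,a'_\ell\ll\log N$. Thus $f=(\Lambda-\Lambda^\sharp)1_I$ satisfies $|f|\le K$ and
$$f=1_I(\Lambda_{\rm II}+\Lambda_{\rm I}\nu-\Lambda^\sharp\nu)+1_I(\Lambda_{\rm I}-\Lambda^\sharp)(1-\nu).$$

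In the last term, replace each $\Lambda_{\alpha_j}$ by $\Lambda_{\alpha_j}^D$. By Lemma~\ref{truncation}, this costs at most $1/Q$ in mean absolute value. Then $\Lambda_{\rm I}-\Lambda^\sharp$ becomes a sum of $(QD)^{O(1)}$ functions $w(n)e(\theta n)$, where $w$ has supremum and total variation $(QD)^{O(1)}$ on $I$. Write $w$ as a combination of indicator functions of intervals. By Lemma~\ref{nu} and invariance under modulation, the resulting term has $U^k$ norm at most $(QD)^{O(1)}P^{-2^{-k-1}}\le1/Q$.

Each of the other three terms is a combination of convolutions $a*b$ with $a$ supported on $(Q,N/Q]$.
\begin{itemize}
\item For $\Lambda_{\rm II}$ this is clear, and the two factors are bounded by $1$ and $\log N$.
\item In $\Lambda_{\rm I}\nu$, take $m=p\ell$ as the first variable and split $\log(mn)=\log m+\log n$. Since $p>Q^2$, the number $m$ determines $p$ and $\ell$. The factors are bounded by $(\log N)^{O(1)}$.
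\item In $\Lambda^\sharp\nu$, write the argument as $pn$ and replace $\Lambda_\alpha(pn)$ by $(1-p^{-\alpha})\Lambda_\alpha(n)$. This is exact unless $p\mid n$, so it costs at most $K/P$ in mean absolute value. For each $j$ and $\rho$ we get a convolution with coefficient $\pm\eta_j$, whose factors are $O(P^{\Re\rho-1}\log N)$ and $O(B^9)$. By Lemma~\ref{zero sum}, $\sum_\rho P^{\Re\rho-1}\le3$.
\end{itemize}
Split each $a$ into dyadic ranges $(M/2,M]$, and restrict $b$ to $n\le2N/M$. Since $K^B=Q^{1/B}$, the hypotheses of Proposition~\ref{lowering} now follow from (\ref{small}). Its conclusion would contradict Proposition~\ref{major}. Hence $\|f\|_{U^k}<1/K$.
\end{proof}

Let $\psi_1,\dots,\psi_t$ be as in Theorem~\ref{systems}. Define
$$\beta_p:=\Big(\frac p{p-1}\Big)^t\E_{n\in(\Z/p\Z)^d}1_{p\nmid\psi_1(n)\cdots\psi_t(n)},\qquad\mfr S:=\prod_p\beta_p.$$
The product converges by (a). By (b), we have $\beta_p\ge p^{-d}$ for all $p$. For $p>2t$, (b) also gives $\beta_p\ge(1-t/p)(1-1/p)^{-t}\ge\exp(-O(t^2/p^2))$. Therefore
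\begin{equation}\label{series}
\mfr S\ge\exp(-O(k^2)).
\end{equation}
Let $\mfr m$ be the probability measure on $\hZ^d$ which is the product over $p$ of the uniform measures on $\{y\in\Z_p^d:p\nmid\psi_1(y)\cdots\psi_t(y)\}$.

\begin{prop}\label{count}
Suppose that $H\le Q$. Let $\mc R\subset[-N,N]^d$ be a box on which every $\psi_i$ takes values in $I$. Then
$$\sum_{n\in\mc R\cap\Z^d}\prod_{i=1}^t\Lambda(\psi_i(n))=\mfr S\int_{\mc R}\int_{\hZ^d}\prod_{i=1}^tZ_Q(\psi_i(x),\psi_i(y))\,d\mfr m(y)\,dx+O(N^dK^{-1/2}).$$
\end{prop}
\begin{proof}
We first replace $\Lambda$ by $\Lambda^\sharp$, one factor at a time. View the sum as a sum over $G^d$, and expand $1_{\mc R}$ in characters, which costs a factor $O(\log N)^d$. As $N'>2H^2$, the linear parts remain nonzero and non-proportional modulo $N'$. So, given $i$, there are $y_1,\dots,y_k\in G^d$ with $\dot\psi_i(y_a)=1$ for all $a$, such that every other $\dot\psi_j$ vanishes at one of them. Replace $n$ by $n+\sum_ax_ay_a$ and apply (\ref{box}) in $x\in G^k$. By Proposition~\ref{uniform} and (\ref{small}), the total error is $O(N^dK^{-1/2})$.

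Now expand each $\Lambda^\sharp$. There are $Q^{O(k)}$ terms, each with a coefficient of size at most $\Theta^k$. Each term has the form
\begin{equation}\label{term}
\sum_{n\in\mc R\cap\Z^d}\prod_i\overline{\chi_i}(\psi_i(n))\Lambda_{\gamma_i}(\psi_i(n))\psi_i(n)^{\rho_i-1},
\end{equation}
where $\chi_i=\chi_{\rho_i}$ and each $\gamma_i$ is one of the $\alpha_j$. Each form takes any given value at most $(2N+1)^{d-1}$ times. By H\"older's inequality and Lemma~\ref{truncation}, we may therefore replace each $\Lambda_{\gamma_i}$ by $\Lambda^D_{\gamma_i}$, with an error $N^dQ^{O(k)-B/3}$.

The arithmetic factor is then a sum of at most $D^k$ functions with period and size $(QD)^{O(k)}$. The factor $\prod_i\psi_i(x)^{\rho_i-1}$ is $1$-bounded and has gradient $O(Q^3N^{-1/2})$. So the sum is the mean of the first factor times the integral of the second, with an error $(QD)^{O(k)}N^{d-1/2}$. The image under $\psi_i$ of Haar measure on $\hZ^d$ has density at most $Q$, so Lemma~\ref{truncation} also lets us undo the truncation in the mean. Thus (\ref{term}) equals
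$$\mfr S_\chi(\gamma)\int_{\mc R}\prod_i\psi_i(x)^{\rho_i-1}\,dx+O(N^dQ^{-B/4}).$$
Here, writing $\chi_{i,p}$ for the $p$-component of $\chi_i$,
$$\mfr S_\chi(\gamma):=\prod_p\int_{\Z_p^d}\prod_i\overline{\chi_{i,p}}(\psi_i(y))\Big(1-\frac{c_p(\psi_i(y))}{p^{1+\gamma_i}-1}\Big)\,dy.$$

We claim that $\mfr S_\chi$ is holomorphic near the polydisc $|\gamma_i|\le1/(4k)$ and bounded there by $Q^{O(k^3)}$. On this polydisc, $|p^{1+\gamma_i}-1|\ge p^{1-1/(4k)}/3$. Let $\Delta\le Q^{O(k^2)}$ be the product of the conductors of the $\chi_i$, one nonzero coefficient of each $\dot\psi_i$, and one nonzero $2\times2$ minor of each pair $\dot\psi_i,\dot\psi_j$, all in absolute value. A prime $p\mid\Delta$ contributes at most $4^kp^{1/4}$, so these primes give $\Delta^{O(k)}$ in all. If $p\nmid\Delta$, expand the product over $i$. The linear terms have mean zero. By pairwise independence, a product of $j\ge2$ factors $c_p(\psi_i)$ has mean at most $4p^{j-2}$ in absolute value. So the local factor is $1+O(4^kp^{-7/4})$, and the product of these factors is at most $\exp(O(4^k))\le Q$. This proves the claim.

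Applying Lemma~\ref{extrapolation} in each variable in turn gives
$$\sum_{j_1,\dots,j_t}\eta_{j_1}\cdots\eta_{j_t}\mfr S_\chi(\alpha_{j_1},\dots,\alpha_{j_t})=\mfr S_\chi(0)+O(Q^{-B/2}).$$
Finally $\mfr S_\chi(0)=\mfr S\int\prod_i\overline{\chi_i}(\psi_i(y))\,d\mfr m(y)$. The proposition follows on summing over $\rho_1,\dots,\rho_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{systems}]
Put $Q_1=H^{B^3}$, $Q_2=H^{B^6}$ and $N=H^{B^{18}}$. Then (\ref{range}) holds both for $Q=Q_1$ and for $Q=Q_2$. By (c) and Cramer's rule, the system $\dot\psi_i(x)\ge1$ has a solution $x_0$ with coordinates at most $(kH)^k$ in absolute value. Let $Y=N(kH)^{-k-3}$ and $\mc R=Yx_0+[0,Y/(2kH)]^d$. This box satisfies the hypotheses of Proposition~\ref{count}. By (\ref{series}), we have $\mfr S\operatorname{vol}(\mc R)\ge N^dH^{-O(k^3)}$. There are two cases.

Suppose that $\mc Z(Q_2)$ has an exceptional zero of conductor at most $Q_1$. Take $Q=Q_2$. By Lemmas~\ref{classical}(ii) and~\ref{zero sum}, $Z_Q(x,y)\ge\lambda/3\gg1/Q_1$ for all $x\in I$ and all $y$. So the main term in Proposition~\ref{count} is at least $N^dQ_1^{-O(k)}$, while the error is $O(N^dQ_1^{-B/2})$.

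Otherwise take $Q=Q_1$. Every zero in $\mc Z(Q_1)$ is then a non-exceptional member of $\mc Z(Q_2)$. Lemma~\ref{zero sum}, applied with $Q_2$, gives $Z_{Q_1}(x,y)\ge9/10$ for $x\in I$. So the main term is at least $N^dH^{-O(k^3)}$, while the error is $O(N^dH^{-B/2})$.

In both cases the weighted count is at least $N^{d-1/4}$. The points at which some $\psi_i$ is a proper prime power, or two of the $\psi_i$ coincide, contribute at most $N^{d-1/2}(\log N)^{O(k)}$. Hence the $\psi_i$ take distinct prime values at some point of $\mc R$. These values are at most $N=H^{\exp(O(k^3))}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $1\le a\le q$. Apply Theorem~\ref{systems} to the forms $a+q(x+iy)$ with $0\le i<k$, taking $H=3kq$ and $k+2$ in place of $k$. Conditions (a) and (c) are clear, and (b) holds with $y=0$ and a suitable $x$. The resulting primes are at most $(3kq)^{\exp(O(k^3))}\le(2q)^{\exp(O(k^3))}$.
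\end{proof}

\end{document}
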